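\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Og}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Qa}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Det}{\mathrm{det}}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\title[Traces of the Neretin group]{On the traces of the Neretin group and the types of their von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regular representations of the Neretin group $\N_{d,k}$ and of its amenable open subgroup $\Og_{d,k}$ are known to be of type II.
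We determine all densely defined lower semicontinuous traces on the full group C$^*$-algebra of $\N_{d,k}$.
Each is a multiple of the Plancherel trace plus an integral of characters of explicit admissible representations, so only the multiples of the Plancherel trace are of type II.
We also characterize the unitary representations of $\N_{d,k}$ which weakly contain the regular one.
Factoriality, C$^*$-simplicity and the unique trace property of $\N_{d,k}$ are special cases.
In contrast, $\Og_{d,k}$ has a continuum of mutually disjoint traces of type II.
\end{abstract}

\maketitle

\section{Introduction}
Let $d,k\geq2$. The Neretin group $\N=\N_{d,k}$, which goes back to \cite{ne}, acts by local similarities on the boundary of a rooted tree $\mathcal T_{d,k}$.
Its local isometries form an amenable open subgroup $\Og=\Og_{d,k}$; see Section 3.1.
P.-E. Caprace, A. Le Boudec and N. Matte Bon showed that $\N$ is not of type I (\cite{cbb}).
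R. Arimoto then proved that $L(\Og)$ is of type II (\cite{ar}), and B. Morando that $L(\Og)$ and $L(\N)$ are II$_\infty$ factors (\cite{mo}).
Most recently, T. Kamagami proved that the reduced C$^*$-algebra of $\N$ is simple and that its traces are the multiples of the Plancherel trace $\tau_{\mathrm{Pl}}$ (\cite{ka}).
Here and below, a \textbf{trace} on a C$^*$-algebra is a densely defined lower semicontinuous tracial weight.

These results concern \textbf{tempered} representations, that is, those weakly contained in the regular representation. We remove this restriction.
New traces then appear.
Let $W$ be the $\mathbb Z/2$-graded Hilbert space $\C^{1|1}$ or, if $d$ is odd, either $\C^{1|1}$ or $\C^{0|d+1}$.
Then $W$ is isomorphic to its graded symmetric power $S^dW$, and every even unitary $v\colon W\to S^dW$ defines a representation $\rho_v$ of $\N$ on an inductive limit of tensor powers of $W$ (Section 3.1).
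It is \textbf{admissible}: every compact open subgroup has a finite dimensional space of fixed vectors.
Our main theorem says that these representations account for all the new traces.

\begin{main}\label{A}
The irreducible admissible unitary representations of $\N$ are exactly the irreducible summands of the $\rho_v$.
Every trace on the full group C$^*$-algebra $C^*(\N)$ has the form
\[
\tau=c\,\tau_{\mathrm{Pl}}+\int\operatorname{Tr}\circ\,\sigma\;d\eta(\sigma),
\]
where $c\geq0$ and $\eta$ is a measure on the set of these representations.
If $\tau\neq0$ and $\pi$ is the associated representation, then $\pi(\Og)''$ is of type II if and only if $\pi(\N)''$ is, if and only if $\tau=c\,\tau_{\mathrm{Pl}}$.
\end{main}

The proof rests on a dichotomy for arbitrary unitary representations $\pi$.
Cut $\partial\mathcal T_{d,k}$ into $n$ balls. The symmetric group $\Sy_n$ acts on the vectors fixed by the automorphism groups of the $n$ corresponding subtrees.
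Let $\Phi(\pi)$ be the set of Young diagrams which occur in this way.
The \textbf{defect} of a diagram is the number of its boxes outside the first row and the first column; for odd $d$, it is the smaller of this number and the number of boxes outside the first $d+1$ columns.
The defect of $\pi$ is the supremum of the defect over $\Phi(\pi)$.

\begin{main}\label{B}
For a unitary representation $\pi$ of $\N$, the following are equivalent.
\begin{enumerate}
\item $\pi$ weakly contains the regular representation of $\N$.
\item $\pi|_{\Og}$ weakly contains the regular representation of $\Og$.
\item $\pi$ has infinite defect.
\end{enumerate}
They hold if $\pi\neq0$ is tempered, or if $\pi\neq0$ has matrix coefficients vanishing at infinity.
\end{main}

The tempered case is the C$^*$-simplicity theorem of \cite{ka}. The unique trace property and the factoriality of $L(\N)$ also follow; see the end of Section 4.2.
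One may ask whether the same rigidity holds for representations of $\Og$ which need not extend to $\N$. It does not.

\begin{main}\label{C}
There are traces $\tau_t$, $0<t\leq1$, on $C^*(\Og)$ whose associated representations are of type II, mutually disjoint, and disjoint from the regular representation.
Moreover, the irreducible admissible representations of $\Og$ separate the points of $C^*(\Og)$.
\end{main}

We do not classify the traces on $C^*(\Og)$, nor tracial weights which are not densely defined.
To prove Theorem \ref{B}, we observe that $\Phi(\pi)$ is stable under a plethysm, and we study such sets by means of valuations on Schur positive symmetric functions.
For Theorem \ref{A}, a dimension count splits a trace into a part of defect zero and a part whose local Hecke algebras contain arbitrarily large matrix algebras.
The second part is then handled with commuting algebras on disjoint balls, an idea used for the reduced algebra in \cite{ka}.

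\section{Preliminaries}
\subsection{Traces and von Neumann algebras}
Our reference is \cite{d}, and Hilbert spaces are separable.
A trace $\tau$ on a C$^*$-algebra $B$ is finite on projections.
It has an associated representation $\pi$, and it comes from a faithful normal semifinite trace on $\pi(B)''$, also denoted by $\tau$ (\cite[Chapter 6]{d}).
If $(p_n)$ is an increasing approximate unit of projections, then $\tau(x)=\sup_n\tau(p_nxp_n)$ for $x\geq0$.
If $B$ is separable and its irreducible representations act by compact operators, then $\tau=\int\operatorname{Tr}\circ\,\sigma\,d\eta(\sigma)$ for a measure $\eta$ on $\widehat B$ (\cite[Section 8.8]{d}).
Finally, a von Neumann algebra with no finite type I summand contains a unital copy of $M_r(\C)$ for every $r$.

\subsection{Symmetric functions}
We use the notation of \cite[Chapter I]{ma}.
Let $\Lambda_+$ be the set of nonzero finite sums of Schur functions $s_\lambda$, including $s_\emptyset=1$.
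A diagram $\lambda$ \textbf{occurs} in $f$ if $s_\lambda$ is one of the summands.
We write $h_n=s_{(n)}$, $h_1^\perp$ for the derivation which removes a box, and $\bar\lambda$ for $\lambda$ without its first row.
The plethysm
\[
\theta f=f[h_d]
\]
is a ring homomorphism preserving $\Lambda_+$.
If $|\mu|=n$, then $\theta s_\mu$ is the characteristic of the representation of $\Sy_{dn}$ induced from $\Sy_d\wr\Sy_n$, acting through the representation $\mu$ of $\Sy_n$.

An \textbf{alphabet} $X$ is a set of variables, called letters, each even or odd.
Its signature is $p|q$ if it has $p$ even and $q$ odd letters.
The hook Schur functions $s_\lambda[X]$ of \cite{br} have nonnegative coefficients and satisfy $s_\lambda[X+Y]=\sum_\nu s_\nu[X]s_{\lambda/\nu}[Y]$.
A single even letter fills horizontal strips, and a single odd letter fills vertical strips.
Let $\delta_X(\lambda)=\delta_{p|q}(\lambda)$ be the number of boxes of $\lambda$ outside the first $p$ rows and the first $q$ columns.
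Then $s_\lambda[X]\neq0$ if and only if $\delta_X(\lambda)=0$.
Let $S^dX$ be the alphabet of monomials of degree $d$ in $X$ with no repeated odd letter, with their natural parities. Then $(\theta f)[X]=f[S^dX]$.

For $f\in\Lambda_+$, let $\delta_X(f)$ be the minimum of $\delta_X$ over the diagrams occurring in $f$.
It is the lowest degree in $U$ of $f[X+U]$, where $U$ is an infinite even alphabet. Hence
\begin{equation}\label{delta}
\begin{gathered}
\delta_X(fg)=\delta_X(f)+\delta_X(g),\qquad \delta_X(\theta f)\geq\delta_{S^dX}(f),\\
\delta_X(\theta f)=0\iff\delta_{S^dX}(f)=0 .
\end{gathered}
\end{equation}
The \textbf{special} signatures are $F=1|1$ and, only for odd $d$, $E=0|d+1$.
They are fixed by $S^d$, and the defect is the minimum of $\delta_X$ over special $X$.
Diagrams with $\delta_F=0$ are called hooks.
We write $f[1|t]$ for the value of $f$ at an even letter $1$ and an odd letter $t$. A hook with $\ell\geq1$ rows has $s_\lambda[1|t]=t^{\ell-1}(1+t)$.

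\begin{lemma}\label{facts}
\begin{enumerate}
\item The only hook occurring in $\theta^mh_1$ is the row $(d^m)$.
\item For $m\geq2$, the multiplicity of $(d^m-2,2)$ in $\theta^mh_1$ is $m-1$.
\item Let $X$ be special. There is a diagram $\nu$ occurring in $\theta^2h_1$, with $\delta_X(\nu)>0$, which has the following property. If $\delta_X(\lambda)>0$ and $\lambda$ contains a diagram of $\theta^4h_1$ on which $\delta_X$ vanishes, then $\lambda\supset\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from $(\theta^mh_1)[1|t]=1+t$.
For (2), $\theta^mh_1$ is induced from the trivial representation of the automorphism group of the $d$-ary tree of height $m$. This group has one orbit on leaves and $m$ orbits on pairs of leaves.

In (3), take $\nu=(d^2-2,2)$ if $X=F$.
If $X=E$, transpose all diagrams, which replaces $\theta$ by the $d$-th exterior power.
For $V=\C^{d+1}$ we have $\wedge^d\wedge^dV\cong\Det^{d-1}\otimes V$.
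So the only diagram of the fourth iterate with at most $d+1$ rows is that of $\Det^{(d-1)(d^2+1)}\otimes V$, and it has $d+1$ rows of length at least $d$.
For $V=\C^{d+2}$ we have $\wedge^d\wedge^dV\cong\Det^d\otimes(\wedge^d\wedge^2V)^*$.
The diagrams of $\wedge^d\wedge^2$ are those of size $2d$ with Frobenius symbol $(a_1-1,a_2-1,\dots\,|\,a_1,a_2,\dots)$ (\cite[I.5, Example 9]{ma}).
The choice $(a_1,a_2)=(d-1,1)$ has $d$ rows, the first of length $d-1$.
It gives a diagram $\nu$ of $\wedge^d\wedge^d$ with $d+2$ rows of length at most $d$, the last of length $1$. This $\nu$ is as required.
\end{proof}

\begin{lemma}\label{longrow}
Let $\mu\neq\emptyset$ and $\alpha$ be diagrams with $\alpha_1\geq2|\mu|$.
For all large $m$, the diagram $\lambda$ of size $|\mu|d^m$ with $\bar\lambda=\alpha$ occurs in $\theta^ms_\mu$.
\end{lemma}

\begin{proof}
Let $c_m(\beta)$ be the coefficient of $s_\beta[U]$ in $(\theta^ms_\mu)[1+U]$.
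The function $s_\lambda[1+U]$ is a sum of distinct $s_\beta[U]$ with $\beta\supset\bar\lambda$, and $\beta=\bar\lambda$ is among them.
So any $\lambda$ has multiplicity at most $c_m(\bar\lambda)$ in $\theta^ms_\mu$, and it suffices to show that $c_m(\alpha)>\sum_{\beta\subsetneq\alpha}c_m(\beta)$ for large $m$.

Write $g[h_1+\dots+h_d]=g+Rg$. Then $(\theta^ms_\mu)[1+U]=(1+R)^m(s_\mu[1+U])$.
The operator $R$ kills constants and raises degrees. Its part raising the degree by one is the derivation $R_1=h_2h_1^\perp$.
The part of lowest positive degree of $s_\mu[1+U]$ is a Schur function $s_\gamma$, of degree $b\leq|\mu|$.
Put $a=|\alpha|\geq2b$. By the binomial formula, $c_m(\beta)=O(m^{a-b-1})$ for $|\beta|<a$, and
\[
c_m(\alpha)=\binom m{a-b}\langle R_1^{a-b}s_\gamma,s_\alpha\rangle+O(m^{a-b-1}).
\]
By the Leibniz rule, $R_1^bs_\gamma$ contains $h_2^b$ as a summand, and so $R_1^{a-b}s_\gamma$ contains $h_2^bh_1^{a-2b}$.
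Since $\alpha\supset(2b)$, the leading coefficient is positive.
\end{proof}

\subsection{Valuations}
\begin{definition}
A \textbf{valuation} is a map $\omega$ from $\Lambda_+$ to a totally ordered abelian group such that $\omega(f+g)=\max(\omega(f),\omega(g))$ and $\omega(fg)=\omega(f)+\omega(g)$.
\end{definition}

The next lemma is a tropical form of the Edrei--Thoma theorem. Boolean and tropical versions of that theorem appear in \cite{bg} and \cite{ri}; we need arbitrary value groups and give a direct proof.
The weight of a monomial in weighted letters is the sum of the weights of its factors.

\begin{lemma}\label{thoma}
For every valuation $\omega$ there is an infinite alphabet $X=\{x_1,x_2,\dots\}$ with weights $w_1\geq w_2\geq\cdots$ such that $\omega(f)$ is the largest weight of a monomial of $f[X]$ for all $f\in\Lambda_+$.
\end{lemma}

\begin{proof}
We extend functions on diagrams to $\Lambda_+$ by taking maxima.
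Put $w_1=\omega(h_1)$. Then $\omega_0(\lambda)=\omega(s_\lambda)-|\lambda|w_1$ is a valuation, and $\omega_0(\lambda)=\omega_0(s_\lambda h_1)$.
Hence $\omega_0$ is nonincreasing under inclusion and vanishes on arbitrarily large diagrams. It therefore vanishes on all rows or on all columns.

Suppose it vanishes on all rows. For $n\geq\lambda_1$, every diagram of $s_\lambda h_n$ contains $(n,\bar\lambda)$, so
\[
\omega_0(\lambda)=\omega_0(s_\lambda h_n)\leq\omega_0((n,\bar\lambda))\leq\omega_0(\lambda).
\]
Thus $\omega_0(\lambda)=\omega_1(\bar\lambda)$ for a nonincreasing function $\omega_1$, and $\omega_0(f)=\omega_1(f[1+U])$.
Every diagram of $(s_\lambda s_\mu)[1+U]$ contains a diagram of its summand $s_{\bar\lambda}s_{\bar\mu}$.
Hence $\omega_1(s_{\bar\lambda}s_{\bar\mu})=\omega_0(s_\lambda s_\mu)=\omega_1(\bar\lambda)+\omega_1(\bar\mu)$.
So $\omega'(s_\beta)=\omega_1(\beta)+|\beta|w_1$ is a valuation with $\omega'(h_1)\leq w_1$. For an even letter $x_1$ we obtain
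\[
\omega(s_\lambda)=\max\{|\lambda/\beta|w_1+\omega'(s_\beta)\mid s_{\lambda/\beta}[x_1]\neq0\},
\]
and the maximum is attained at $\beta=\bar\lambda$.
If $\omega_0$ vanishes on all columns, the transposed argument applies with $x_1$ odd.

Now repeat the construction with $\omega'$, and so on.
Every monomial of $s_\lambda[X]$ has weight at most $\omega(s_\lambda)$. Removing a full row or column at each step gives a monomial of exactly this weight.
\end{proof}

\begin{lemma}\label{invariant}
If a valuation satisfies $\omega\circ\theta=\omega$, then $\omega(h_1)\leq0$.
\end{lemma}

\begin{proof}
Take $X$ as in Lemma \ref{thoma}. We first show that $X$ and $S^dX$ have the same number $N(s)\leq\infty$ of letters of weight at least $s$, for each $s$.
For a finite weighted alphabet $Y$, let $c_Y(i,j)$ be the larger of the $i$-th largest even weight and the $j$-th largest odd weight, a missing weight being $-\infty$.
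The largest weight in $s_\lambda[Y]$ is $\sum_{(i,j)\in\lambda}c_Y(i,j)$.
Indeed, insert the letters in order of decreasing weight. An initial segment of signature $p|q$ fills at most the boxes of $\lambda$ in the first $p$ rows or the first $q$ columns, and all these bounds are attained simultaneously.
Apply this to the $i\times j$ rectangle with and without its corner.
For $Y=\{x_1,\dots,x_m\}$ and large $m$, invariance gives $c_Y(i,j)=c_{S^dY}(i,j)$.
Thus $X$ has at least $i$ even or at least $j$ odd letters of weight at least $s$ if and only if $S^dX$ does. Varying $i$ and $j$ proves the assertion.

Suppose $w_1>0$. Take a letter of $S^dX$ of weight $w_1$ and delete its lightest factor.
The remaining monomial $M$ has a weight $c$ with $dc\geq(d-1)w_1$, so $c>0$ and $w_1\leq2c$.
Call a letter moderate if its weight is at least $-mc$ for some integer $m$. The factors of $M$ are moderate.
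If $x_i$ were the first letter which is not moderate, counting in $X$ would give $N(w_i+c)=i-1=N(-mc)$ for large $m$.
This is impossible, since $Mx_i\in S^dX$ has weight $w_i+c<-mc$.
So all letters are moderate.

Let $N'(s)$ count the letters of $S^dX$ of weight at least $s$ which are not divisible by $M$. Then $N'(-mc)\to\infty$. Counting the multiples of $M$ separately gives
\[
N(s+c)\geq N(s)-(d-1)+N'(s+c).
\]
Since $N(3c)=0$, induction shows that every $N(-mc)$ is finite.
For large $m$ the inequality then gives $N(-mc+c)>N(-mc)$, which is absurd.
\end{proof}

We say that $f\in\Lambda_+$ \textbf{meets} a set $\Phi$ of diagrams if a member of $\Phi$ occurs in $f$. Congruences are taken modulo $d-1$.

\begin{proposition}\label{dichotomy}
Let $\Phi$ be a set of nonempty diagrams of sizes $\equiv k$. Suppose that, for all $f,g\in\Lambda_+$,
\begin{equation}\label{coherent}
fg\text{ meets }\Phi\iff f\,\theta g\text{ meets }\Phi .
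\end{equation}
Then either the defect is bounded on $\Phi$, or $\Phi$ contains every nonempty diagram of size $\equiv k$.
\end{proposition}

\begin{proof}
\emph{Case 1: some diagram is contained in no member of $\Phi$.}
Call a finite signature $X$ attained if every diagram with $\delta_X=0$ is contained in a member of $\Phi$.
Only finitely many signatures are attained.
There is $j$ such that every $\lambda\in\Phi$ satisfies $\delta_X(\lambda)\leq j$ for some attained $X$.
Indeed, any sequence in $\Phi$ has a subsequence along which the first $p$ rows and the first $q$ columns tend to infinity while the others stay bounded, for some finite $p,q$.
Then $p|q$ is attained and $\delta_{p|q}$ is bounded on the subsequence.

By \eqref{delta} and \eqref{coherent}, $S^dX$ is attained whenever $X$ is. For the same reason, every $\mu\in\Phi$ satisfies $\delta_{S^dX}(\mu)\leq j$ for some attained $X$.
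If $p\geq2$, then $S^d(p|q)$ has more than $p$ even letters, so $p|q$ cannot be attained.
This also excludes $1|q$ for $q\geq2$, and $0|q$ for $q>d$ when $d$ is even, since their images under $S^d$ have at least two even letters.
When $d$ is odd, $S^d(0|q)=0|\binom qd$ and $\binom qd>q$ for $q\geq d+2$, so these $q$ are excluded too.
For each remaining $X$, the alphabet $S^dX$ is contained in one of special signature. Hence the defect is at most $j$ on $\Phi$.

\emph{Case 2: every diagram is contained in a member of $\Phi$.}
Write $f\preceq g$ if $ug$ meets $\Phi$ whenever $u\in\Lambda_+$ and $uf$ meets $\Phi$.
Write $f\sqsubseteq g$ if $Pf\preceq Pg$ for some $P\in\Lambda_+$.
This is a preorder in which $f+g$ is a least upper bound of $f$ and $g$, and $uf\sqsubseteq ug$ if and only if $f\sqsubseteq g$.
Its equivalence classes therefore form a cancellative monoid, whose group of fractions is lattice ordered with $f/u\vee g/u=(f+g)/u$.
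Every abelian lattice ordered group embeds, as a group and a lattice, in a product of totally ordered groups (\cite[Chapter XIII]{bi}).
Each coordinate gives a valuation, which is $\theta$-invariant by \eqref{coherent}.
Lemma \ref{invariant} yields $h_1\sqsubseteq1$, that is,
\[
Ph_1\preceq P\quad\text{for some }P\in\Lambda_+ .
\]

Fix $r>\deg P$, and let $\nu$ be any diagram with $|\nu|+r\equiv k$.
By assumption $s_\nu h_1Ph_1^n$ meets $\Phi$ for some $n$, hence so does $s_\nu h_1P$.
Thus $s_\nu h_1^i$ meets $\Phi$ for some $1\leq i\leq r$, and $i\equiv r$.
By \eqref{coherent} we may replace a factor $h_1$ by $h_d$, and hence by $h_1^d$. So $s_\nu h_1^r$ meets $\Phi$.

Now let $\mu\neq\emptyset$ have size $n\equiv k$, and take $\nu=(nd^m-2n-r,2n)$.
Every $\lambda$ occurring in $s_\nu h_1^r$ has $\bar\lambda\supset(2n)$ and $|\bar\lambda|\leq2n+r$.
For large $m$, Lemma \ref{longrow} shows that all these $\lambda$ occur in $\theta^ms_\mu$.
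So $\theta^ms_\mu$ meets $\Phi$, and $\mu\in\Phi$.
\end{proof}

\section{Neretin groups}
\subsection{The groups and their representations}
Let $A$ be the automorphism group of the rooted $d$-ary tree, acting on its boundary $C=\{1,\dots,d\}^{\mathbb N}$, and let $\partial\mathcal T_{d,k}=\{1,\dots,k\}\times C$. In this section we also allow $k=1$.
A \textbf{ball} of depth $m\geq0$ is obtained by prescribing the first $m+1$ coordinates. Deleting them identifies the ball with $C$.
Each ball is the union of $d$ children, and of $d^m$ descendants in the $m$-th generation.
A \textbf{partition} will always be a partition into balls.
It is \textbf{adapted} to a homeomorphism $g$ if $g$ maps each of its balls onto a ball by an element of $A$.

The Neretin group $\N=\N_{d,k}$ consists of the homeomorphisms of $\partial\mathcal T_{d,k}$ which have an adapted partition; see \cite{gl}.
It is unimodular, and the compact open subgroups $A^{\Pa}$, for partitions $\Pa$, form a basis at the identity.
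We write $p_L$ for the averaging projection of a compact subgroup $L$, and $p_{\Pa}$ when $L=A^{\Pa}$.
The subgroup $\Og$ is the increasing union of the compact groups $\Og^{(m)}=A\wr\Sy_{kd^m}$, which permute the balls of depth $m$.
The elements supported in a union of $n$ disjoint balls form a closed subgroup isomorphic to $\N_{d,n}$. It is nonamenable, as it fixes no probability measure on this union.

Let $\pi$ be a unitary representation of $\N$.
A bijection $\Pa\to\Qa$ between partitions is induced by an element of $\N$ to which $\Pa$ is adapted, unique modulo $A^{\Pa}$.
So the range of $\pi(p_{\Pa})$, for an enumerated partition, depends only on $n=|\Pa|$. We denote it by $H_n$; it is a representation of $\Sy_n$.
Subdividing a ball identifies $\N_{d,k}$ with $\N_{d,k+d-1}$, so $H_n$ is defined for all positive $n\equiv k$. Put $H_n=0$ for other $n$.

\textbf{Splitting} a ball into its children gives an isometry from $H_n$ onto the vectors of $H_{n+d-1}$ which are symmetric in these children.
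Splittings of different balls commute, and splittings are compatible with permutations.
Conversely, such data for all large $n$ define a representation on the inductive limit over partitions: $g$ acts through the bijection $\Pa\to g\Pa$, where $\Pa$ is adapted to $g$.
This is consistent with refinement because split vectors are symmetric, and successive symmetrization shows that the $A^{\Pa}$-fixed space is the given one.
The construction is modelled on that of V. Jones for Thompson's groups (\cite{jo}).
It shows that decompositions and intertwiners can be read off from the $H_n$ with $n$ large.

Let $\Phi(\pi)$ be the set of diagrams occurring in the $H_n$.
By Frobenius reciprocity, $s_\lambda s_\mu$ meets $\Phi(\pi)$ if and only if the representation $\lambda\boxtimes\mu$ of $\Sy_{|\lambda|}\times\Sy_{|\mu|}$ occurs in $H_{|\lambda|+|\mu|}$.
Splitting the last $|\mu|$ balls shows that $\Phi(\pi)$ satisfies \eqref{coherent}.

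\begin{definition}
Let $W$ be a graded Hilbert space of special signature and $v\colon W\to S^dW\subset W^{\otimes d}$ an even unitary.
The representation $\rho_v$ is given by $H_n=W^{\otimes n}$ for $n\equiv k$, where $\Sy_n$ acts with the Koszul sign rule and a ball is split by applying $v$ to its factor.
\end{definition}

Thus $\rho_v$ is admissible and has defect zero.
For $W=\C^{1|1}$, up to a scalar which does not affect $\rho_v$, the map $v$ sends the even basis vector to its $d$-th power and multiplies the standard odd vectors by some $\zeta\in\mathbb T$.
The tensors with one odd factor give a representation $\kappa_\zeta$ on $L^2(\partial\mathcal T_{d,k})$, the quasi-regular one twisted by a character of the Radon--Nikodym cocycle. We have $\rho_v=\bigoplus_{r\geq0}\wedge^r\kappa_\zeta$.

\subsection{Hecke algebras on balls}
Let $\He=p_AC^*(\N_{d,1})p_A$.
Through the subgroup supported in a ball, $\He^{**}$ acts on the vectors fixed by the copy of $A$ on that ball.
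This gives $n$ commuting actions on $H_n$. They are permuted by $\Sy_n$, and each commutes with splitting the other balls.

For a projection $e\in\He^{**}$, a ball has \textbf{label} $e$ for a vector $\xi$ if $e$, acting at that ball, fixes $\xi$.
We denote by $[e_1\cdots e_n]\subset H_n$ the space of vectors with labels $e_1,\dots,e_n$.
Inside the brackets, $e^a$ stands for $a$ balls with label $e$, and $S^ae$ stands for $a$ balls with label $e$ in which the vector is symmetric. Dots stand for further balls.
With $e^\perp=1-e$, symmetrization gives an equivalence of projections in $\pi(\N)''$,
\begin{equation}\label{binom}
[\cdots S^d1]\sim\bigoplus_{i=0}^d\,[\cdots S^{d-i}e\;S^ie^\perp].
\end{equation}
The $i$-th summand corresponds to the part of the left side in which exactly $i$ of the $d$ balls have label $e^\perp$ and the others have label $e$.

For special $X$, define a projection $z_{X,m}\in\He$ as follows: split the ball into its $d^m$ descendants and project onto the isotypic components of $\Sy_{d^m}$ with $\delta_X=0$.
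By \eqref{delta}, these projections decrease with $m$, to a limit $z_X\in\He^{**}$.
The children of a ball with label $z_X$ have label $z_X$, since the condition $\delta_X=0$ passes to subdiagrams.
By Lemma \ref{facts}(1), $z_{F,m}$ projects onto the symmetric vectors, so $z_{E,m}z_{F,m}=0$ for $m\geq2$.
Put $z_E=0$ for even $d$, and set
\[
z=z_E+z_F,\qquad y=1-z .
\]

\begin{lemma}\label{few}
If $\pi$ has defect at most $j$, then $[y^{j+1}\cdots]=0$.
\end{lemma}

\begin{proof}
Otherwise $[y_m^{j+1}\cdots]\neq0$ for some $m\geq2$, where $y_m=1-\sum_Xz_{X,m}$.
Splitting these $j+1$ balls $m$ times shows that some product $s_{\lambda^1}\cdots s_{\lambda^{j+1}}h_1^n$ meets $\Phi(\pi)$, where every $\lambda^i$ has positive defect.
By \eqref{delta}, all diagrams in this product have defect greater than $j$.
\end{proof}

\subsection{Representations of defect zero}
\begin{proposition}\label{zero}
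Let $\pi\neq0$, and suppose that $H_n=[z^n]$ for all large $n$.
Then $\pi$ is contained in a direct integral of representations $\rho_v$, and $\pi$ is not tempered.
\end{proposition}

\begin{proof}
We work with large $n$ throughout.
Every vector of $[\cdots S^d1]$ comes from splitting a ball, so $[\cdots S^{d-1}z_F\,z_E]=0$ by \eqref{binom}.
Splitting a ball with label $z_F$ then gives $[\cdots z_Fz_E]=0$.
Thus $H_n=[z_F^n]\oplus[z_E^n]$, compatibly with splitting, and we may assume that $H_n=[z_X^n]$ for one special $X$.

We claim that $\delta_X=0$ on $\Phi(\pi)$. Let $\nu$ be as in Lemma \ref{facts}(3).
No large member of $\Phi(\pi)$ contains $\nu$. Otherwise, since $\nu$ occurs in $\theta^2h_1$, splitting some ball twice would give a nonzero $\nu$-isotypic vector, contrary to $z_{X,2}=1$.
Now take a nonzero $\mu$-isotypic vector in $H_{|\mu|}$, split all balls $m$ times with $m$ large, and choose $\lambda$ for which its $\lambda$-component is nonzero.
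Then $\lambda$ occurs in $\theta^ms_\mu$. Looking at the last four splittings, we see that $\lambda$ contains a diagram of $\theta^4h_1$ with $\delta_X=0$.
Hence $\delta_X(\lambda)=0$, and $\delta_X(\mu)=0$ by \eqref{delta}.

\emph{The case $X=F$.}
For a partition $\Qa$ of $C$, put $b_{\Qa}=p_A-p_Ap_{A\wr\Sy(\Qa)}p_A\in\He$.
This element is positive, and its kernel consists of the vectors symmetric in the balls of $\Qa$.
Let $q\in\He^{**}$ be the projection onto the common kernel of all $b_{\Qa}$.
We show that vectors are antisymmetric in any two balls with label $q^\perp$, and symmetric in any two balls with label $q$.

Take $\xi\in H_n$ and split one ball into its $d^m$ descendants.
Choose $s=|\Qa|$ of these and subdivide each according to $\Qa$.
Since the original ball has label $z_F$, the vector $\xi$ is symmetric in the $s$ copies of each ball of $\Qa$.
Its diagrams for $\Sy_{s^2}$ are therefore hooks with at most $s$ rows, and have $\delta_{1|0}<s$.
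A product of $s$ Schur functions whose diagrams are not rows has $\delta_{1|0}\geq s$.
Hence the product of the copies of $b_{\Qa}$ at any $s$ descendants kills $\xi$.

Let $b=b_{\Qa_1}+\dots+b_{\Qa_l}$, let $e$ be its kernel projection, and put $R=\sum_i|\Qa_i|$.
By the pigeonhole principle, the product of the copies of $b$ at any $R$ descendants kills $\xi$. So does the product of the copies of $e^\perp$.
If $d^m>R$, every component of $\xi$ with respect to the labels $e,e^\perp$ therefore has two descendants with label $e$, and it is symmetric in them.
Thus $[S^2e^\perp\,1\cdots]\neq0$ would imply $[S^2e^\perp\,S^2e\cdots]\neq0$.
A nonzero vector in the latter space has six orthogonal translates under $\Sy_4$, and their span contains the diagram $(2,2)$, which is not a hook.
So $[S^2e^\perp\,1\cdots]=0$. Letting $e$ decrease to $q$ proves the antisymmetry.

Next suppose that two balls have label $q$ for $\xi$, and let $\sigma$ exchange a child of the first with a child of the second.
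Cut each of the two balls into $s$ balls, keeping these children intact.
Then $\xi$ is $\Sy_s\times\Sy_s$-invariant, so its diagrams for $\Sy_{2s}$ are among the hooks $(2s)$ and $(2s-1,1)$.
The invariant vector in the latter is $(1,\dots,1,-1,\dots,-1)$, whence $\|\sigma\xi-\xi\|^2\leq4\|\xi\|^2/s$.
As $s$ can be arbitrarily large, $\sigma\xi=\xi$. A product of $d$ such $\sigma$ exchanges the two balls, which proves the symmetry.

It follows that a ball has label $q$ if and only if all its children do.
Consequently, splitting maps $[\cdots q]$ onto $[\cdots q^d]$, and maps $[\cdots q^\perp]$ onto the summand $i=1$ of \eqref{binom} for $e=q$.
So the number $r$ of labels $q^\perp$ is preserved, and we may assume that it is constant.
Splitting balls with label $q$ identifies the spaces $[(q^\perp)^rq^{n-r}]$ with a single Hilbert space $\M$, and $H_n=\M\otimes\wedge^r\C^n$.
Splitting a ball with label $q^\perp$ is then the corresponding map for $\wedge^r\kappa_1$, tensored with a unitary of $\M$.
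This unitary is independent of the ball by antisymmetry, and independent of $n$ because splittings commute.
Its spectral decomposition exhibits $\pi$ as a direct integral of the $\wedge^r\kappa_\zeta$.
In this model, the vectors of $[(q^\perp)^rq^{n-r}]$ are fixed by the nonamenable subgroup supported in the last ball. So $\pi$ is not tempered.

\emph{The case $X=E$.}
Twist each $H_n$ by the sign character. Since $d$ is odd, splittings remain compatible with permutations, and they now map onto antisymmetric vectors.
All diagrams have at most $d+1$ rows.
Put $V=\C^{d+1}$ and $G=\mathrm U(V)$.
By Schur--Weyl duality, $V^{\otimes n}\mapsto H_n$ extends to a linear $*$-functor $H$ from finite dimensional polynomial representations of $G$ to Hilbert spaces.
Splitting gives unitaries
\[
\beta\colon H(V\otimes Y)\to H(\wedge^dV\otimes Y),
\]
natural in $Y$, which commute when applied to different tensor factors.

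We extend this structure to all finite dimensional unitary representations $Y$ of $G$.
Apply $\beta$ to all factors of $\Det\subset V^{\otimes(d+1)}$. Since $\wedge^{d+1}\wedge^dV\cong\Det^d$, we get natural unitaries $H(Y)\to H(\Det^{d-1}\otimes Y)$ whenever $\Det^{-1}\otimes Y$ is polynomial.
Use them for large $m$ to define
\[
\widetilde H(Y)=\varinjlim_mH(\Det^{m(d-1)}\otimes Y).
\]
The unitaries $\beta$ pass to $\widetilde H$, and $\widetilde H(Y)=H(Y)$ canonically if $\Det^{-1}\otimes Y$ is polynomial.
This applies to $Y=\wedge^d\wedge^dV\otimes V^{\otimes(n-1)}\cong\Det^{d-1}\otimes V^{\otimes n}$.
Splitting one ball twice in $H$ and undoing these splittings in $\widetilde H$ therefore gives a unitary $H_n\to\widetilde H(V^{\otimes n})$.
It does not depend on the ball, since any two choices agree with the map obtained by splitting both balls.
Hence it intertwines permutations and, for $n\geq2$, splittings.

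Let $\M=\bigoplus_Y\widetilde H(Y)\otimes\overline Y$, the sum over irreducible $Y$. Then $\widetilde H(Y)=(\M\otimes Y)^G$ naturally.
Bounded natural transformations $\widetilde H(Y_1\otimes\cdot)\to\widetilde H(Y_2\otimes\cdot)$ correspond bijectively to $G$-equivariant operators $\M\otimes Y_1\to\M\otimes Y_2$.
So $\beta$ is given by a unitary $B\colon\M\otimes V\to\M\otimes\wedge^dV$ with $B_{12}B_{13}=B_{13}B_{12}$ in leg notation.
By unitarity, also $B_{12}B_{13}^*=B_{13}^*B_{12}$.
The matrix entries of $B$ thus generate a commutative C$^*$-algebra on $\M$, and $B$ is a direct integral of unitaries $v\colon V\to\wedge^dV$.
The inclusions $H_n\subset\M\otimes V^{\otimes n}$ embed $\pi$ in the corresponding direct integral of the $\rho_v$.

Suppose that $\pi$ is tempered. We use an operator valued measure as in \cite[Lemma 4.2]{ka}.
Arveson's extension theorem gives an equivariant unital completely positive map $\Psi$ from $B(L^2(\N))$ to the operators on the space of $\pi$.
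Fix a boundary point $x$, and put $Q(c)=\Psi(1_{\{g\mid gx\in c\}})$ for a ball $c$.
The balls of a partition give positive operators $Q_1,\dots,Q_n$ on $H_n$ with sum $1$.
They are permuted by $\Sy_n$, and each commutes with splitting the other balls.
They therefore pass to $\widetilde H$ and are given by one positive operator $Q_0$ on $\M\otimes V$. For every $n$, the sum of its $n$ copies on $\M\otimes V^{\otimes n}$ is at most $1$.
Taking normalized partial traces gives $n(\mathrm{id}\otimes\mathrm{tr})(Q_0)\leq1$.
Hence $Q_0=0$, contradicting $\sum_iQ_i=1$.
\end{proof}

\begin{remark}
In $\wedge^r\kappa_\zeta$, the projection $q$ selects the even basis vector. So $[(q^\perp)^rq^{n-r}]$ is one dimensional and cyclic for $n>r$, and $\wedge^r\kappa_\zeta$ is irreducible.
For even $d$, these are all the representations in Theorem \ref{A}.
\end{remark}

\section{Proofs of Theorems}
\subsection{Proof of Theorem \ref{B}}
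The algebra $C^*(\Og)$ is the closure of the increasing union of the algebras $B_m\cong\C[\Sy_{n_m}]$, where $n_m=kd^m$ and $B_m$ consists of the functions on $\Og^{(m)}/A^{n_m}$.
As $\Og$ is amenable, (2) says that $\pi$ is faithful on every $B_m$. This means that $\Phi(\pi)$ contains all diagrams of the sizes $n_m$.
So (2) and (3) are equivalent by Proposition \ref{dichotomy}. Clearly (1) implies (2).

Assume (2). The indicator function of $\Og^{(m)}$ defines a state of $C^*(\Og)$, which extends to a state of $\pi(C^*(\N))$.
We obtain a positive definite function $\varphi_m(g)=\langle g\xi,\xi\rangle$ on $\N$ which agrees with $1_{\Og^{(m)}}$ on $\Og$, and whose representation is weakly contained in $\pi$.

Let $g\notin\Og$. Comparing total measures, we find a ball $c$ in an adapted partition whose image has smaller depth, say by $i\geq1$.
For large $m$, let $L$ be the group of elements of $\Og^{(m)}$ supported in $gc$.
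Then $L'=g^{-1}Lg$ is the group of elements of $\Og^{(m+i)}$ supported in $c$.
Since $L$ fixes $\xi$,
\[
|\varphi_m(g)|^2\leq\|p_Lg\xi\|^2=\langle p_{L'}\xi,\xi\rangle=[L':L'\cap\Og^{(m)}]^{-1}\longrightarrow0 .
\]
Thus $\varphi_m\to1_{\Og}$ pointwise. The convergence is uniform on compact sets, since all these functions are $\Og^{(0)}$-invariant.
So $\pi$ weakly contains $\ell^2(\N/\Og)$.
By \cite[Corollary 4.5]{cbb}, the quasi-regular representation attached to a closed amenable subgroup of $\N$ is weakly equivalent to the regular representation. This proves (1).

For the last assertion, let $\pi\neq0$ have finite defect.
By Lemma \ref{few}, there is a largest $b\geq0$ such that $[y^b1^n]\neq0$ for some $n\geq1$.
The subgroup $\N_{d,n}$ supported in the last $n$ balls acts on the space of all $A^b$-fixed vectors for which the first $b$ balls have label $y$.
By maximality of $b$, this representation satisfies the hypothesis of Proposition \ref{zero}, so it is not tempered.
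Temperedness passes to restrictions to closed subgroups and to subrepresentations. Hence $\pi$ is not tempered.

Finally, choose a diagram $\lambda$, of size $n$, which is contained in no member of $\Phi(\pi)$, and a unit vector $\xi$ fixed by some $A^{\Pa}$.
Fix $n$ distinct boundary points and let $\Sy_n$ permute the balls of depth $m$ around them.
For large $m$ we have $\sum_{\sigma\in\Sy_n}\chi^\lambda(\sigma)\langle\pi(\sigma)\xi,\xi\rangle=0$, where $\chi^\lambda$ is the character of $\lambda$.
As $m\to\infty$, each $\sigma\neq1$ leaves every compact subset of $\N$.
Since $\chi^\lambda(1)\neq0$, the coefficient of $\xi$ does not vanish at infinity. \qed

\begin{remark}
Every finite defect occurs. The diagrams of $\kappa_1^{\otimes(j+1)}$ have at most $j+1$ boxes below the first row and include $(n-j-1,j+1)$ for large $n\equiv k$. So this representation has defect $j$.
\end{remark}

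\subsection{Proof of Theorem \ref{A}}
Let $\tau$ be a trace on $C^*(\N)$ and $\pi$ its associated representation.
For a subspace whose projection lies in $\pi(\N)''$, we write $\dim$ for the trace of that projection. All $\dim H_n$ are finite.

\emph{Step 1: $[z^ay^b]=0$ for $a,b\geq1$.}
Splitting the last ball maps $[z^ay^b]$ onto the orthogonal complement, in $[z^ay^{b-1}S^d1]$, of the image of $[z^ay^{b-1}z]$.
The latter image lies in the summand $i=0$ of \eqref{binom} for $e=z$. Therefore
\begin{align*}
\dim[z^ay^b]&\geq\sum_{i=1}^d\dim[z^ay^{b-1}\,S^{d-i}z\;S^iy]\geq\dim[z^{a-1}y^b\,z\,S^{d-1}z]\\
&\geq\dim[z^{a-1}y^b\,S^dz]\geq\dim[z^ay^b].
\end{align*}
The second inequality keeps only the term $i=1$, and the last comes from splitting a ball with label $z$.
All four are equalities. Since the trace is faithful, two conclusions follow.
\begin{itemize}
\item[(a)] If some ball has label $z$, then a ball with label $y$ splits into exactly one child with label $y$ and $d-1$ children with label $z$.
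\item[(b)] If some ball has label $y$, then a vector which is symmetric in $d-1$ balls with label $z$ is symmetric in these together with any further ball with label $z$.
\end{itemize}
Take $\xi\in[z^ay^b]$ and split a ball with label $y$ into its $d^m$ descendants.
By (a), $\xi=\sum_c\xi_c$, where for $\xi_c$ the descendant $c$ has label $y$ and all other descendants have label $z$.
The vector $\xi_c$ is symmetric in the $d-1$ siblings of $c$. By (b), it is symmetric in all descendants other than $c$.
So only the hooks $(d^m)$ and $(d^m-1,1)$ occur in $\xi$.
As $m$ is arbitrary, the original ball has label $z_F$ as well as $y$. Hence $\xi=0$.

Thus $H_n=[z^n]\oplus[y^n]$. For $n\geq2$ both summands are preserved by splitting, because one ball is left untouched.
We obtain a central decomposition $\pi=\pi_z\oplus\pi_y$, and accordingly $\tau=\tau_z+\tau_y$.

\emph{Step 2: $\tau_y$ is a multiple of $\tau_{\mathrm{Pl}}$.}
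We work in $\pi_y$. For a ball $c$, let $M_c$ be the von Neumann algebra generated by $\He$ acting at $c$.
Suppose that it has a summand of type I$_r$ with $r<\infty$, and let $\rho$ be the representation of $\N_{d,1}$ generated by the corresponding subspace.
Then $\rho(\He)''$ is this summand.
By Lemma \ref{facts}(2), $(d^m-2,2)\notin\Phi(\rho)$ for $m>r+1$, since otherwise $\rho(\He)$ would contain $M_{m-1}(\C)$.
So $\rho$ has finite defect by Proposition \ref{dichotomy}.
But all balls have label $y$ in $\pi_y$, and hence in $\rho$. This contradicts Lemma \ref{few}.
Thus $M_c$ contains a unital copy of $M_r(\C)$ for every $r$.

Let $\Pa$ be adapted to $g\notin A^{\Pa}$. We show that $\tau_y(gp_{\Pa})=0$.
There are distinct $c_1,c_2\in\Pa$ and a ball $c\subset c_1\cap gc_2$.
Refine $\Pa$ to $\Qa$ by cutting $c_1$ into balls of the depth of $c$, and $c_2$ into balls of the depth of $g^{-1}c$.
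Then $gp_{\Pa}$ is an average of elements $x=hp_{\Qa}$ with $h\in gA^{\Pa}$.
For each such $h$, the balls $c$ and $h^{-1}c$ are distinct members of $\Qa$.
Let $u$ be a unitary of $M_r(\C)\subset M_c$, and put $u'=h^{-1}uh\in M_{h^{-1}c}$. Then
\[
\tau_y(x)=\tau_y(uxu^*)=\tau_y(xu'u^*).
\]
The two copies of $M_r(\C)$ commute and act unitally on the range of $p_{\Qa}$.
There the Haar average of $u'u^*$ is $1/r$ times the flip.
So $|\tau_y(x)|\leq\tau_y(p_{\Qa})/r$ for every $r$, and $\tau_y(x)=0$.

If $f$ is locally constant and compactly supported, every sufficiently fine $\Pa$ is adapted to all elements of its support, and $f=fp_{\Pa}$.
Hence $\tau_y(f)=f(1)\operatorname{vol}(A^{\Pa})\tau_y(p_{\Pa})$.
Applying this to averaging projections shows that $\operatorname{vol}(A^{\Pa})\tau_y(p_{\Pa})$ does not depend on $\Pa$.
So $\tau_y$ agrees with a multiple of $\tau_{\mathrm{Pl}}$ on every corner $p_{\Pa}C^*(\N)p_{\Pa}$, and therefore everywhere.

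\emph{Step 3: conclusion.}
Let $J$ be the common kernel of the $\rho_v$. By Proposition \ref{zero}, $\tau_z$ is a trace on $C^*(\N)/J$.
Each corner $p_{\Pa}(C^*(\N)/J)p_{\Pa}$ embeds in an algebra of continuous matrix valued functions on the compact space of all $v$.
A pure state of the corner extends to a pure state of that algebra, which is a vector state at one point $v$.
So every irreducible representation of $C^*(\N)/J$ is a summand of some $\rho_v$. In particular it is admissible, and acts by compact operators.
The integral formula now follows from Section 2.1.

If $\sigma$ is irreducible and admissible, apply the above to the trace $\operatorname{Tr}\circ\,\sigma$, whose representation is a multiple of $\sigma$.
The corners of this representation are finite dimensional and those of the regular representation are not. So $\tau_y=0$ and $\sigma$ vanishes on $J$.

Finally, the corners of $\pi_z(\N)''$ and $\pi_z(\Og)''$ by the $p_{\Pa}$ are subhomogeneous, so both algebras are of type I.
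If $\pi_z=0$ and $\tau\neq0$, then $\pi(\Og)''\cong L(\Og)$ and $\pi(\N)''\cong L(\N)$, which are of type II (\cite{ar}, \cite{mo}). \qed

\begin{remark}
If $\tau$ factors through the reduced C$^*$-algebra, then $\pi_z=0$ by Proposition \ref{zero}. This recovers the unique trace property of \cite{ka}.
Applied to $\tau_{\mathrm{Pl}}$ cut by a central projection, it recovers the factoriality of $L(\N)$ from \cite{mo}.
\end{remark}

\subsection{Proof of Theorem \ref{C}}
Let $p_m$ be the unit of $B_m\cong\C[\Sy_{n_m}]$.
The block $\mu$ of $B_m$ embeds in the block $\lambda$ of $B_{m+1}$ with multiplicity $\langle\theta s_\mu,s_\lambda\rangle$.
The chain rule $h_1^\perp\theta f=h_{d-1}\,\theta(h_1^\perp f)$ gives
\[
(h_1^\perp\theta f)[1|t]=(1+t)\,(h_1^\perp f)[1|t].
\]
Hence there is a trace $\tau_t$ on the AF algebra $C^*(\Og)$ which assigns
\[
(1+t)^{-m}(h_1^\perp s_\lambda)[1|t]
\]
to a minimal projection in the block $\lambda$ of $B_m$. Let $\pi_t$ be its representation.

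If $\lambda$ has $\ell$ rows, then $(h_1^\perp s_\lambda)[1|t]$ is a sum of at most four monomials $t^i$ with $\ell-2\leq i\leq\ell$.
It vanishes unless $\delta_F(\lambda)\leq1$, which leaves at most two diagrams for given $m$ and $\ell$.
Fix $l$. The rank of $p_l$ in the block $\lambda$ of $B_m$ is the multiplicity of $\lambda$ in $\theta^{m-l}h_1^{n_l}$, and
\begin{equation}\label{binomial}
(h_1^\perp\theta^{m-l}h_1^{n_l})[1|t]=n_l(1+t)^{n_l-1+m-l}.
\end{equation}
Comparing degrees in $t$, we see that $p_lB_mp_l$ has only $O(m)$ blocks of nonzero trace.
Their minimal projections have trace at most $4(1+t)^{-m}$. So, for fixed $r$, the total trace of the blocks of size at most $r$ tends to $0$.
The unit of a type I$_r$ summand of $p_l\pi_t(\Og)''p_l$ annihilates all larger blocks, so it has trace zero.
These corners are therefore of type II$_1$. Since $p_l\uparrow1$, the algebra $\pi_t(\Og)''$ is of type II.

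Give the blocks of $p_lB_mp_l$ probabilities proportional to their traces.
By \eqref{binomial}, the number of rows differs by at most $2$ from a binomial random variable with parameters $m+O(1)$ and $t/(1+t)$.
Let $t<t'$, choose $s$ with $t/(1+t)<s<t'/(1+t')$, and let $e_m\in B_m$ be the sum of the units of the blocks with at most $sm$ rows.
The law of large numbers gives $\tau_t(p_l-p_le_m)\to0$ and $\tau_{t'}(p_le_m)\to0$ for each $l$.
Thus $\pi_t(e_m)\to1$ and $\pi_{t'}(e_m)\to0$ strongly, and the two representations are disjoint.
Each $\pi_t$ kills some blocks, whereas every nonzero subrepresentation of the regular representation is faithful on $C^*(\Og)$, because $L(\Og)$ is a factor (\cite{mo}).
So $\pi_t$ is disjoint from the regular representation.

For the last assertion, let $\mu$ have size $n=n_m$. Let $\mu^*$ be $\mu$ if $d$ is odd and its transpose if $d$ is even, and form $\mu^+$ by adding $d-1$ columns of length $n$ to $\mu^*$.
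By Schur--Weyl duality, the $\Sy_d^n$-fixed space of the representation $\mu^+$ is the weight space $(d,\dots,d)$ of the $\mathrm{GL}_n$-module with highest weight $\mu^+$.
This module is $\Det^{d-1}$ times the module with highest weight $\mu^*$.
So $\Sy_n$ acts on the weight space by $\mathrm{sgn}^{d-1}\otimes\mu^*=\mu$.
The inductive limit of $\mu,\mu^+,\mu^{++},\dots$ is therefore a representation of $\Og$ in which the range of every $p_l$, $l\geq m$, is an irreducible $B_l$-module.
It is irreducible and admissible, and it does not vanish on the block $\mu$.
The direct sum of these representations is faithful on every $B_m$, and hence on $C^*(\Og)$. \qed

\begin{remark}
The diagrams $\mu,\mu^+,\mu^{++},\dots$ contain arbitrarily large squares, yet the representation they define is not faithful on $C^*(\Og)$.
So the implication from (3) to (2) in Theorem \ref{B} also fails for representations of $\Og$ alone.
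\end{remark}

\end{document}
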